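\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=27mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\re}{Re}
\title{P\'olya's conjecture for Neumann eigenvalues of cylinders,
sectors of revolution and perforated shells}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove the strict Neumann P\'olya inequality, in every dimension, for all
cylinders and for all sectors of solids of revolution. The base of the cylinder,
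the meridian of the solid and the opening angle are arbitrary. The inequality
for spherical shells is extended to shells with a small prismatic hole of
arbitrary cross-section. For every bounded open set we prove the sharp
semiclassical lower bound for Neumann Riesz means of order $1/2$, previously
known from order $1$. We also prove P\'olya's inequality for every bounded open
set up to a factor, which is $8/(3\pi)$ in the plane, $3/4$ in space and at
least $1/4$ in all dimensions. The main tool is a comparison of the Neumann form
with a one-dimensional matrix Schr\"odinger operator.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

The Neumann half of P\'olya's conjecture predicts that the counting function of
a Euclidean domain never falls below its Weyl term \cite{Polya1954,Polya1961}.
Li \cite{Li} verified it for concentric spherical shells in all dimensions by
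separating variables and estimating Bessel phases. He notes that this approach
needs new angular estimates for higher-dimensional annular sectors, and a new
radial input beyond concentric geometry. We use a different method, which needs
neither explicit eigenfunctions nor boundary regularity. It treats sectors of
shells, concentric or not, as members of a much larger class, and it gives new
bounds for all domains.

For a Hermitian form $q$ on a space $X$, let $\ind(q;X)$ be the supremum of the
dimensions of the subspaces on which $q$ is negative definite. For a nonempty
bounded open set $\Omega\subset\R^d$, put
\begin{equation}\label{eq:count}
 Q_{\Omega,\Lambda}(u)=\int_\Omega\bigl(|\nabla u|^2-\Lambda|u|^2\bigr),
 \qquad N^<_\Omega(\Lambda)=\ind\bigl(Q_{\Omega,\Lambda};H^1(\Omega)\bigr).
\end{equation}
If the Neumann spectrum $0=\lambda_0\le\lambda_1\le\cdots$ is discrete, then
$N^<_\Omega(\Lambda)=\#\{j\ge0:\lambda_j<\Lambda\}$. In general it is the rank,
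possibly infinite, of the spectral projection onto $[0,\Lambda)$. The
semiclassical constants are
\[
 L_{\gamma,d}=\int_{\R^d}(1-|\eta|^2)_+^\gamma\frac{d\eta}{(2\pi)^d}
 =\frac{\Gamma(\gamma+1)}{(4\pi)^{d/2}\,\Gamma(\gamma+1+d/2)},
\]
and the conjecture reads $N^<_\Omega(\Lambda)\ge L_{0,d}|\Omega|\Lambda^{d/2}$.

\subsection{The strict inequality for domains of constant thickness}

We say that $\Omega$ has \emph{constant linear thickness} if, after a rigid
motion,
\begin{equation}\label{eq:linear}
 \Omega=\{(x',t):x'\in\omega,\ a(x')<t<a(x')+T\}.
\end{equation}
Here $\omega\subset\R^{d-1}$ is nonempty, bounded and open, $a$ is bounded and
continuous, and $T>0$. We say that $\Omega$ has \emph{constant angular
thickness} if, after a rigid motion,
\begin{equation}\label{eq:angular}
 \Omega=\{(r\cos\varphi,r\sin\varphi,y):(r,y)\in M,\
          a(r,y)<\varphi<a(r,y)+\alpha\}.
\end{equation}
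Here $M\subset(0,\infty)\times\R^{d-2}$ is nonempty, bounded and open, $a$ is
continuous, and $0<\alpha\le2\pi$. Nothing is assumed about the topology or the
boundary of $\omega$ or $M$.

\begin{theorem}[Strict P\'olya inequality]\label{thm:main}
Let $d\ge2$, and let $\Omega\subset\R^d$ have constant linear or constant
angular thickness. Then
\begin{equation}\label{eq:polya}
 N^<_\Omega(\Lambda)>L_{0,d}|\Omega|\Lambda^{d/2}\qquad(\Lambda>0).
\end{equation}
When the spectrum is discrete, this says that
$\lambda_j<\bigl(j/(L_{0,d}|\Omega|)\bigr)^{2/d}$ for all $j\ge1$.
\end{theorem}

A \emph{solid of revolution} is a nonempty bounded open set invariant under the
rotations of the $(x_1,x_2)$-plane. We write $\varphi$ for the polar angle in
that plane. Taking $a=0$ gives the following cases.

\begin{corollary}[Cylinders and sectors]\label{cor:sectors}
Inequality \eqref{eq:polya} holds for
\begin{enumerate}
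\item[(i)] every cylinder $\omega\times(0,T)$ with $\omega\subset\R^{d-1}$
 nonempty, bounded and open;
\item[(ii)] every sector $\Sigma\cap\{0<\varphi<\alpha\}$, $0<\alpha\le2\pi$, of
 every solid of revolution $\Sigma\subset\R^d$.
\end{enumerate}
\end{corollary}

Part (ii) includes sectors of any opening angle of concentric and eccentric
shells, spheroids, circular cones and solid tori. Any closed invariant set may
be removed from these solids first. For $\alpha=2\pi$ the sector is $\Sigma$ cut
along a half-hyperplane.

Theorem~\ref{thm:main} does not cover the uncut solid, and so it does not
reprove the shell theorem of \cite{Li}. For the uncut solid we obtain the
inequality up to the contribution of a single angular mode. Let
$N^{\rm ax}_\Sigma(\Lambda)$ be the index of $Q_{\Sigma,\Lambda}$ on the
functions in $H^1(\Sigma)$ that do not depend on $\varphi$.

\begin{proposition}[Uncut solids]\label{prop:closed}
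For every solid of revolution $\Sigma\subset\R^d$ and every $\Lambda>0$,
\[
 N^<_\Sigma(\Lambda)+N^{\rm ax}_\Sigma(\Lambda)>L_{0,d}|\Sigma|\Lambda^{d/2}.
\]
\end{proposition}

\subsection{Arbitrary domains}

For $\gamma>0$ the Riesz mean is
\[
 R_\gamma(\Omega;\Lambda)
 =\gamma\int_0^\Lambda(\Lambda-E)^{\gamma-1}N^<_\Omega(E)\,dE,
\]
which equals $\sum_j(\Lambda-\lambda_j)_+^\gamma$ for a discrete spectrum.
P\'olya's conjecture is the case $\gamma=0$ of the next inequality. Kr\"oger's
theorem \cite{Kroger,Laptev} is the range $\gamma\ge1$.

\begin{theorem}[Riesz means of order one half]\label{thm:riesz}
For every $d\ge1$, every nonempty bounded open set $\Omega\subset\R^d$, and every
$\gamma\ge1/2$,
\[
 R_\gamma(\Omega;\Lambda)>L_{\gamma,d}|\Omega|\Lambda^{\gamma+d/2}
 \qquad(\Lambda>0).
\]
\end{theorem}

The constant is optimal by Weyl's law. For the counting function itself,
Kr\"oger's theorem gives P\'olya's bound multiplied by $2/(d+2)$. We improve
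this factor for every $d\ge2$ and remove its decay with the dimension.

\begin{theorem}[P\'olya's inequality up to a factor]\label{thm:factor}
For every $d\ge1$, every nonempty bounded open set $\Omega\subset\R^d$, and every
$\Lambda>0$,
\[
 N^<_\Omega(\Lambda)\ge\max\Bigl\{c_d,\frac14\Bigr\}
 L_{0,d}|\Omega|\Lambda^{d/2},\qquad
 c_d=\frac{2\,\Gamma(d/2+1)}{\sqrt\pi\,\Gamma((d+3)/2)}.
\]
\end{theorem}

The first values are
\[
\begin{array}{c|cccc}
 d&1&2&3&4\\ \hline
 2/(d+2)&2/3&1/2&2/5&1/3\\
 c_d&1&8/(3\pi)\approx0.849&3/4&32/(15\pi)\approx0.679
\end{array}
\]
Thus a planar domain of any topology satisfies
$\lambda_j|\Omega|\le\frac32\pi^2j\approx14.80j$. Kr\"oger's bound is
$8\pi j\approx25.13j$, and the conjectured bound is $4\pi j\approx12.57j$.

\subsection{Removal of a rough hole from a shell}

The \emph{enhanced Neumann P\'olya inequality} of He, Jiang, Lin and Wang
\cite{HJLW} asks for $b_1,b_2>0$ such that
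\begin{equation}\label{eq:enhanced}
 N^<_\Omega(\Lambda)\ge L_{0,d}|\Omega|\Lambda^{d/2}
 +\max\{b_1\Lambda^{(d-1)/2},b_2\}\qquad(\Lambda>0).
\end{equation}
By \cite[Theorem~1.3]{Li}, every shell $\{r<|x|<R\}$ in $\R^d$, $d\ge2$,
satisfies \eqref{eq:enhanced}. A \emph{prism} is a set congruent to $F\times I$,
where $F\subset\R^{d-1}$ is an arbitrary compact set and $I$ is a compact
interval of positive length.

\begin{theorem}[Perforated shells]\label{thm:hole}
Let $d\ge2$. Let $\Omega\subset\R^d$ be a spherical shell, or any bounded
Lipschitz domain satisfying \eqref{eq:enhanced}, and let $K\subset\Omega$ be
compact. There are $\delta,b_1',b_2'>0$ with the following property. For every
prism $Z\subset K$ of diameter at most $\delta$, the set $\Omega\setminus Z$
satisfies \eqref{eq:enhanced} with constants $b_1',b_2'$. In particular it
satisfies \eqref{eq:polya}.
\end{theorem}

The case $Z=\emptyset$ is the shell theorem of \cite{Li}, whose enhanced form is
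an input to the proof. The removal results \cite[Theorem~1.1]{HJLW} and
\cite[Corollary~1.5]{Li} concern a smooth hole $x+aU$, and the admissible size
$a$ depends on the shape $U$. Here the hole must be prismatic, but $\delta$ does
not depend on its cross-section. That cross-section may have infinite perimeter
and infinitely many components.

\subsection{Previous work}

The conjecture holds for tiling domains \cite{Polya1961,Kellner}. Its Neumann
part is known for disks and circular sectors \cite{FLPS}, balls
\cite{FLPSballs,LiBalls}, annuli \cite{DSannuli} and shells \cite{Li}; planar
annular sectors are studied in \cite{DSsectors}. Tang and Wang recently proved
both parts for simply connected planar domains, assumed Lipschitz in the Neumann
case \cite{TWD,TWN}. The interest of Theorem~\ref{thm:main} therefore lies in
dimensions $d\ge3$. Theorems~\ref{thm:riesz} and~\ref{thm:factor} also give new
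information on multiply connected planar domains.

The closest results to Theorem~\ref{thm:main} concern products. Laptev's
argument \cite{Laptev} covers $\Omega_1\times\Omega_2$ when $\Omega_1$ satisfies
the conjecture and has dimension at least two. He and Wang \cite{HW} treat
sufficiently thin products. In \cite[Section~1.3]{HJLW} the inequality is proved
for domains that tile $U\times\R^m$ with $m\ge2$. Two flat directions suffice in
such arguments because they produce a Riesz mean of order one. A single
direction produces order $1/2$. Below order one, Frank and Larson
\cite{FL,FL2} proved that the sharp Riesz inequality holds on convex domains
from some critical exponent $\gamma^N_d<1$. Theorem~\ref{thm:riesz} gives
$\gamma_d^N\le1/2$ and needs no convexity.

Several ingredients of the proofs are borrowed. Band-limited trial functions go
back to Kr\"oger \cite{Kroger}. Treating the transverse variables as an
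operator-valued potential is the device of Laptev and Weidl \cite{LW}, who used
it for upper bounds. Lemma~\ref{lem:sum} is the reverse Lieb--Thirring
inequality of Glaser, Grosse and Martin \cite{GGM} and Schmincke
\cite{Schmincke}. Its matrix form follows from the trace formula in \cite{LW};
see \cite{Weder} for the half-line. Lemma~\ref{lem:phase} uses the classical
matrix Pr\"ufer angle \cite[Chapter~10]{Atkinson}. Eigenphases of a different
unitary family are the basis of \cite{TWD}.

\subsection{Proof strategy and organization}

Write a point of the domain as $(s,y)\in\R\times\R^n$, and use trial functions
whose Fourier transform in $y$ is supported in $\{|\eta|<\sqrt\Lambda\}$. The
term $|\partial_su|^2$ is nonnegative, so integrating it over the whole space can
only raise the form. After this step the domain enters only through an
operator-valued potential $V(s)$. The trace of $V(s)$ is exactly a constant times
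the measure of the slice at $s$. A one-dimensional bound that is linear in
$\int\Tr V$ therefore yields a bound in terms of the volume alone.

Section~\ref{sec:matrix} proves two such bounds, one for the sum of the square
roots of the binding energies and one for their number.
Section~\ref{sec:slice} carries out the comparison. In Section~\ref{sec:strict},
an average over Bloch phases turns the square-root sum into an eigenvalue count,
which proves Theorem~\ref{thm:main}. Sections~\ref{sec:factor}
and~\ref{sec:hole} prove Theorems~\ref{thm:factor} and~\ref{thm:hole}.
Section~\ref{sec:conclusion} describes what remains open.

\section{One-dimensional matrix operators}\label{sec:matrix}

In this section $V$ is a bounded measurable function with values in the
Hermitian $p\times p$ matrices. No sign condition is imposed on $V$. Put
\begin{equation}\label{eq:hform}
 h_{V,\xi}(\psi)=\int\bigl(\|\psi'\|^2+\xi^2\|\psi\|^2
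                -\langle\psi,V\psi\rangle\bigr)\,ds.
\end{equation}

\subsection{The square-root sum}

We include a proof of the following known inequality in the regularity class
that we need.

\begin{lemma}\label{lem:sum}
Suppose that $\|V(s)\|\le Ce^{2s}$ on $\R$ and that $V(s)=0$ for $s\ge b$. Then
\[
 \int_0^\infty\ind\bigl(h_{V,\xi};H^1(\R;\C^p)\bigr)\,d\xi
 \ge\frac14\int_\R\Tr V(s)\,ds.
\]
\end{lemma}

\begin{proof}
Let $H=-d^2/ds^2-V$. For $\re\kappa>-1/2$, the Volterra equation
\[
 m(s,\kappa)=I-\int_{-\infty}^s\frac{1-e^{-2\kappa(s-t)}}{2\kappa}
 V(t)m(t,\kappa)\,dt
\]
has a solution that is analytic in $\kappa$ and bounded for $s\le b$, locally
uniformly in $\kappa$. It satisfies $m\to I$ and $m'\to0$ as $s\to-\infty$. The
matrix $Y=e^{\kappa s}m$ solves $Y''=(\kappa^2-V)Y$. For $s\ge b$ and
$\kappa\ne0$,
\[
 Y=e^{\kappa s}A(\kappa)+e^{-\kappa s}B(\kappa),\qquad
 A(\kappa)=I-\frac1{2\kappa}\int_\R V(t)m(t,\kappa)\,dt.
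\]
Thus $a=\det A$ is meromorphic in $\re\kappa>-1/2$, with no pole except possibly
at zero. For $\re\kappa\ge0$ the Volterra kernel has modulus at most
$1/|\kappa|$. Hence $m=I+O(1/|\kappa|)$ and
\begin{equation}\label{eq:asymptotic}
 a(\kappa)=1-\frac1{2\kappa}\int_\R\Tr V+O(|\kappa|^{-2})
 \qquad(|\kappa|\to\infty,\ \re\kappa\ge0).
\end{equation}
For imaginary $\kappa\ne0$, the matrix $Y^*Y'-Y'^*Y$ does not depend on $s$.
Evaluating it at $\pm\infty$ gives $A^*A-B^*B=I$, so $|a(\kappa)|\ge1$.

By \eqref{eq:asymptotic}, $a$ has finitely many zeros with $\re\kappa>0$. Let
$\kappa$ be one of them. If $0\ne v\in\ker A(\kappa)$, then $\psi=Yv$ decays at
both ends and $H\psi=-\kappa^2\psi$. So $\kappa$ is real, and $-\kappa^2$ has
multiplicity at least $\dim\ker A(\kappa)$.

The order of the zero equals $\dim\ker A(\kappa)$. To see this, suppose that
$A(\kappa)v=0$ and $A'(\kappa)v+A(\kappa)w=0$ for some $w$. Then
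$\psi_1=(\partial_\kappa Y)v+Yw$ decays exponentially at both ends, and
$(H+\kappa^2)\psi_1=-2\kappa\psi$. Pairing with $\psi$ gives $\psi=0$, so $v=0$.
Hence $A'(\kappa)$ induces an isomorphism from the kernel of $A(\kappa)$ to its
cokernel. Expanding the determinant in bases adapted to the kernel and the range
gives the stated order.

List these zeros with their orders as $\kappa_1,\ldots,\kappa_J$. We have shown
that $\ind h_{V,\xi}\ge\#\{j:\kappa_j>\xi\}$. The integral in the lemma is
therefore at least $\sum_j\kappa_j$. The function
\[
 g(\kappa)=\frac1{a(\kappa)}\prod_{j=1}^J\frac{\kappa-\kappa_j}{\kappa+\kappa_j}
\]
is analytic for $\re\kappa>0$ and meromorphic near the imaginary axis. On that
axis $|g|\le1$ away from zero, so $g$ has no pole there. Also $g\to1$ at
infinity. The maximum principle gives $|g|\le1$ in the right half-plane. As
$\kappa\to+\infty$,
\[
 g(\kappa)=1+\frac1\kappa\Bigl(\frac12\int_\R\Tr V-2\sum_j\kappa_j\Bigr)
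 +O(\kappa^{-2}).
\]
The coefficient of $1/\kappa$ must be nonpositive, which proves the lemma.
\end{proof}

\subsection{A phase bound for the count}

\begin{lemma}\label{lem:phase}
Suppose that $k>0$ and $V(s)\le k^2I$ on $(0,b)$. Then
\[
 \ind\bigl(h_{V,0};H^1((0,b);\C^p)\bigr)\ge\frac1{\pi k}\int_0^b\Tr V(s)\,ds.
\]
\end{lemma}

\begin{proof}
Fix $\tau_*>\sup\|V\|$. For $0\le\tau\le\tau_*$, let $Y(s,\tau)$ solve
$Y''=(\tau-V)Y$ with $Y(0)=I$ and $Y'(0)=0$. Then $Y^*Y'=Y'^*Y$. The matrices
$P=kY-iY'$ and $R=kY+iY'$ therefore satisfy
\[
 P^*P=R^*R=k^2Y^*Y+Y'^*Y'>0.
\]
So $U=PR^{-1}$ is unitary, and $U(0,\tau)=I$. Let $\Phi(s,\tau)$ be the
continuous argument of $\det U$ with $\Phi(0,\tau)=0$.

At $\tau=0$, put $S_\pm=kI\pm V/k$. Then
\[
 P'=\tfrac i2(S_+P-S_-R),\qquad R'=\tfrac i2(S_-P-S_+R).
\]
Since $S_-\ge0$ and $U$ is unitary,
\[
 \partial_s\Phi=\Tr S_+-\re\Tr(S_-U)\ge\Tr S_+-\Tr S_-=\frac2k\Tr V.
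\]
It remains to show that the index is at least $\Phi(b,0)/(2\pi)$.

At $\tau=\tau_*$ and for $s>0$,
\[
 Y^*Y'=\int_0^s\bigl(Y'^*Y'+Y^*(\tau_*-V)Y\bigr)>0.
\]
Thus $Y$ is invertible and $G=Y'Y^{-1}>0$. Since $U=(k-iG)(k+iG)^{-1}$,
continuity in $s$ gives $\Phi(s,\tau_*)=-2\Tr\arctan(G/k)$. Choose continuous
functions $\theta_1(\tau),\ldots,\theta_p(\tau)$ such that the $e^{i\theta_j}$
are the eigenvalues of $U(b,\tau)$ and $\theta_j(\tau_*)\in(-\pi,0)$. Their sum
equals $\Phi(b,\tau)$ at $\tau_*$, and hence for all $\tau$.

By the intermediate value theorem, $\theta_j(\tau)\in2\pi\Z$ for at least
$\theta_j(0)/(2\pi)$ values of $\tau\in(0,\tau_*)$. Suppose that $r$ of the
phases lie in $2\pi\Z$ at the same $\tau$. Since $U-I=-2iY'R^{-1}$, the kernel of
$Y'(b,\tau)$ then has dimension $r$. So $-\tau$ is a Neumann eigenvalue of
$-d^2/ds^2-V$ of multiplicity at least $r$. The number of negative eigenvalues
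is therefore at least $\sum_j\theta_j(0)/(2\pi)=\Phi(b,0)/(2\pi)$.
\end{proof}

\section{The slice comparison}\label{sec:slice}

\subsection{The slice operator}

Fix $n\ge0$ and $\Lambda=k^2>0$. Let $\mathcal H=L^2(\{\eta\in\R^n:|\eta|<k\})$,
and let $J:\mathcal H\to L^2(\R^n)$ be the isometry
\[
 (Jf)(y)=(2\pi)^{-n/2}\int_{|\eta|<k}e^{i\eta\cdot y}f(\eta)\,d\eta.
\]
For $n=0$ we take $\mathcal H=\C$ and give $\R^0$ measure one. For a set
$S\subset\R^n$ of finite measure, define the self-adjoint operator $W_S$ on
$\mathcal H$ by
\begin{equation}\label{eq:W}
 \langle f,W_Sf\rangle=\int_S\bigl(\Lambda|Jf|^2-|\nabla Jf|^2\bigr)\,dy.
\end{equation}

\begin{lemma}\label{lem:W}
The operator $W_S$ has norm at most $\Lambda$ and trace norm at most
$2L_{0,n}\Lambda^{1+n/2}|S|$. Its trace is
\[
 \Tr W_S=L_{1,n}\Lambda^{1+n/2}|S|.
\]
\end{lemma}

\begin{proof}
Write $W_S=\Lambda\,J^*\mathbf1_SJ-\sum_i\eta_iJ^*\mathbf1_SJ\eta_i$. Each of
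the two terms lies between $0$ and $\Lambda$. The operator $\mathbf1_SJ$ has a
kernel of modulus $(2\pi)^{-n/2}$ on $S\times\{|\eta|<k\}$. The traces of the two
terms are thus $(2\pi)^{-n}|S|$ times the integrals of $\Lambda$ and of
$|\eta|^2$ over $\{|\eta|<k\}$.
\end{proof}

\subsection{The integrated count}

Let $D\subset(-\infty,b)\times\R^n$ be open, and suppose that its slices
$D_s=\{y:(s,y)\in D\}$ have uniformly bounded measure. Let $w$ be measurable,
with $0\le w(s)\le Ce^{2s}$, $w(s)=0$ for $s\ge b$, and $\int_Dw>0$. Put
\begin{equation}\label{eq:q}
 q_\xi(u)=\int_D\Bigl[|\partial_su|^2+\xi^2|u|^2
 +w(s)\bigl(|\nabla_yu|^2-\Lambda|u|^2\bigr)\Bigr]ds\,dy,
 \qquad \nu(\xi)=\ind\bigl(q_\xi;H^1(D)\bigr).
\end{equation}
The function $\nu$ is even, and nonincreasing for $\xi\ge0$.

\begin{proposition}\label{prop:slice}
Under these assumptions,
\[
 \int_0^\infty\nu(\xi)\,d\xi>\frac14L_{1,n}\Lambda^{1+n/2}\int_Dw(s)\,ds\,dy.
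\]
\end{proposition}

\begin{proof}
Put $V(s)=w(s)W_{D_s}$, and define $h_{V,\xi}$ on $H^1(\R;\mathcal H)$ by
\eqref{eq:hform}. Let $\widetilde\nu(\xi)$ be its index. For
$\psi\in H^1(\R;\mathcal H)$, the function $u(s,y)=(J\psi(s))(y)$ belongs to
$H^1(\R^{1+n})$. Since $J$ is an isometry,
\begin{equation}\label{eq:comparison}
 q_\xi(u)=h_{V,\xi}(\psi)
 -\int_{\R^{1+n}\setminus D}\bigl(|\partial_su|^2+\xi^2|u|^2\bigr).
\end{equation}
On a subspace where $h_{V,\xi}$ is negative definite, the map
$\psi\mapsto u|_D$ is therefore injective, and $q_\xi$ is negative definite on
its image. Hence $\nu\ge\widetilde\nu$.

Let $\Pi_p$ be orthogonal projections of finite rank increasing to the identity
on $\mathcal H$. Restricting to functions with values in the range of $\Pi_p$ and
applying Lemma~\ref{lem:sum} gives
$\int_0^\infty\widetilde\nu\ge\frac14\int\Tr(\Pi_pV\Pi_p)$. By
Lemma~\ref{lem:W} and dominated convergence,
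\begin{equation}\label{eq:relaxed}
 \int_0^\infty\widetilde\nu(\xi)\,d\xi\ge\frac14\int_\R\Tr V
 =\frac14L_{1,n}\Lambda^{1+n/2}\int_Dw>0.
\end{equation}

It remains to prove strictness. By \eqref{eq:relaxed}, the infimum of $h_{V,0}$
on the unit sphere of $L^2(\R;\mathcal H)$ is $-\kappa^2$ for some $\kappa>0$.
We show that it is attained. A minimizing sequence $\psi_j$ is bounded in $H^1$,
so we may assume that it converges weakly to some $\psi$. Then
$\psi_j(s)\rightharpoonup\psi(s)$ for each $s$, with a uniform bound. Each
$V(s)$ is compact and $\|V\|\in L^1(\R)$. Therefore
\[
 \int\langle\psi,V\psi\rangle=\lim_j\int\langle\psi_j,V\psi_j\rangle
 \ge\kappa^2.
\]
So $\psi\ne0$, and lower semicontinuity gives $h_{V,\kappa}(\psi)\le0$. Since
$h_{V,\kappa}\ge0$, the function $\psi$ solves $\psi''=(\kappa^2-V)\psi$.

By uniqueness for this equation, $\psi$ does not vanish identically on
$(b,\infty)$. Now \eqref{eq:comparison} gives $q_\kappa(u)<0$. Hence
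$\nu(\xi)\ge1$ on some interval $(\kappa,\kappa+\varepsilon)$, on which
$\widetilde\nu=0$. This adds at least $\varepsilon$ to the bound
\eqref{eq:relaxed}.
\end{proof}

\section{Proof of the strict inequality}\label{sec:strict}

The formula for $L_{\gamma,d}$ gives
\begin{equation}\label{eq:constants}
 \frac14L_{1,d-1}=L_{1/2,d},\qquad
 \frac1{4\pi}L_{1,d-2}=L_{0,d},\qquad
 \frac1\pi L_{1,d-1}=c_dL_{0,d}.
\end{equation}

\subsection{Riesz means}

\begin{proof}[Proof of Theorem~\ref{thm:riesz}]
Take $D=\Omega$ and $n=d-1$. Let $w$ be the indicator of a bounded interval
containing the projection of $\Omega$ to the $s$-axis. Then
$\nu(\xi)=N^<_\Omega(\Lambda-\xi^2)$, and so
$\int_0^\infty\nu=R_{1/2}(\Omega;\Lambda)$. Proposition~\ref{prop:slice} and
\eqref{eq:constants} prove the case $\gamma=1/2$. For $\gamma>1/2$, use the
Aizenman--Lieb identity \cite{AL}
\[
 R_\gamma(\Omega;\Lambda)
 =\frac{\Gamma(\gamma+1)}{\Gamma(3/2)\Gamma(\gamma-1/2)}
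 \int_0^\Lambda(\Lambda-E)^{\gamma-3/2}R_{1/2}(\Omega;E)\,dE.
\]
The same integral sends $L_{1/2,d}E^{(d+1)/2}$ to
$L_{\gamma,d}\Lambda^{\gamma+d/2}$.
\end{proof}

\subsection{Domains of constant thickness}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $n=d-2$. In case \eqref{eq:linear}, write $x'=(s,y)$ and take $D=\omega$.
Let $w$ be the indicator of a bounded interval containing the projection of
$\omega$ to the $s$-axis.

In case \eqref{eq:angular}, put $s=\log r$, $t=\varphi$ and $T=\alpha$. Take
$D=\{(\log r,y):(r,y)\in M\}$, choose $b$ with $D\subset\{s<b\}$, and let
$w(s)=e^{2s}$ for $s<b$. Because $\alpha\le2\pi$, the parametrization in
\eqref{eq:angular} is injective. Thus $(s,y,t)$ are smooth coordinates on
$\Omega$.

In both cases $\Omega$ corresponds to $\{(s,y)\in D,\ a<t<a+T\}$. Its volume is
$T\int_Dw$, and
\begin{equation}\label{eq:coordinates}
 Q_{\Omega,\Lambda}(U)=\int_D\int_a^{a+T}
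 \Bigl[|\partial_sU|^2+|\partial_tU|^2
 +w\bigl(|\nabla_yU|^2-\Lambda|U|^2\bigr)\Bigr]dt\,ds\,dy.
\end{equation}
Fix $\theta\in\R$ and put $\xi_j=\theta+2\pi j/T$. For finitely many
$u_j\in H^1(D)$, the function $U=\sum_ju_j(s,y)e^{i\xi_jt}$ belongs to
$H^1(\Omega)$. The exponentials are orthogonal on every interval of length $T$,
wherever it begins. Hence
\[
 Q_{\Omega,\Lambda}(U)=T\sum_jq_{\xi_j}(u_j),\qquad\text{and so}\qquad
 N^<_\Omega(\Lambda)\ge\sum_{j\in\Z}\nu(\theta+2\pi j/T).
\]
Average this over $0<\theta<2\pi/T$. Proposition~\ref{prop:slice} and
\eqref{eq:constants} then give
\[
 N^<_\Omega(\Lambda)\ge\frac T\pi\int_0^\infty\nu(\xi)\,d\xi
 >\frac{L_{1,d-2}}{4\pi}\Lambda^{d/2}\,T\int_Dw
 =L_{0,d}|\Omega|\Lambda^{d/2}.
\]
At the energy where the right side equals $j$, at least $j+1$ eigenvalues lie
strictly below $\Lambda$. This is the eigenvalue form of the inequality.
\end{proof}

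\subsection{Uncut solids of revolution}

\begin{proof}[Proof of Proposition~\ref{prop:closed}]
Let $M=\{(r,y):r>0,\ (r,0,y)\in\Sigma\}$, and define $D$ and $w$ as in the
angular case. The axis has codimension two and is removable for $H^1$. So
$u(s,y)e^{im\varphi}\in H^1(\Sigma)$ for all $u\in H^1(D)$ and $m\in\Z$. As
above, $N^<_\Sigma(\Lambda)\ge\sum_{m\in\Z}\nu(m)$ and
$N^{\rm ax}_\Sigma(\Lambda)\ge\nu(0)$. Monotonicity of $\nu$ gives
\[
 N^<_\Sigma(\Lambda)+N^{\rm ax}_\Sigma(\Lambda)
 \ge2\sum_{m\ge0}\nu(m)\ge2\int_0^\infty\nu(\xi)\,d\xi
 >L_{0,d}|\Sigma|\Lambda^{d/2}.\qedhere
\]
\end{proof}

\section{Counting bounds for arbitrary domains}\label{sec:factor}

We prove the two factors in Theorem~\ref{thm:factor} separately.

\subsection{The factor \texorpdfstring{$c_d$}{c\_d}}

Translate $\Omega$ into a slab $(0,b)\times\R^{d-1}$. Put $n=d-1$ and
$V(s)=W_{\Omega_s}$. For $\psi\in H^1((0,b);\mathcal H)$ and $u=J\psi$, the
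comparison used in \eqref{eq:comparison} gives
$Q_{\Omega,\Lambda}(u)\le h_{V,0}(\psi)$. By Lemma~\ref{lem:W}, $V\le k^2$.
Apply Lemma~\ref{lem:phase} to the compressions $\Pi_pV\Pi_p$ and let
$p\to\infty$. With \eqref{eq:constants}, this gives
\[
 N^<_\Omega(\Lambda)\ge\frac1{\pi k}\int_0^b\Tr V
 =\frac{L_{1,d-1}}\pi|\Omega|\Lambda^{d/2}
 =c_dL_{0,d}|\Omega|\Lambda^{d/2}.
\]

\subsection{The factor \texorpdfstring{$1/4$}{1/4}}

Since $c_d\ge3/4$ for $d\le3$, we may assume $d\ge4$. By scaling we may also
assume $\Lambda=1$. Put $\mathcal W=L_{0,d}|\Omega|$, and let $A=W_\Omega$ be the
operator \eqref{eq:W} with $n=d$. If $f\ne0$ lies in the positive spectral
subspace of $A$, then $Q_{\Omega,1}(Jf)<0$. So $N^<_\Omega(1)$ is at least the
number of positive eigenvalues of $A$. Lemma~\ref{lem:W} gives
$\Tr A=2\mathcal W/(d+2)>0$. The Cauchy--Schwarz inequality for the positive
eigenvalues yields
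\begin{equation}\label{eq:rank}
 N^<_\Omega(1)\ge\frac{(\Tr A)^2}{\Tr A^2}.
\end{equation}

The kernel of $A$ is $(2\pi)^{-d}(1-\eta\cdot\eta')\widehat\chi(\eta-\eta')$,
where $\widehat\chi(z)=\int_\Omega e^{-iz\cdot x}dx$. Write $\eta=\zeta+z/2$ and
$\eta'=\zeta-z/2$. For $|z|<2$, put $\beta=|z|^2/4$ and $\rho^2=1-\beta$. If
$|\eta|,|\eta'|<1$, then $|\zeta|<\rho$ and
$1-\eta\cdot\eta'=2\beta+\rho^2-|\zeta|^2$. Let $\omega_d$ be the volume of the
unit ball. Then
\[
 \int_{|\zeta|<\rho}(2\beta+\rho^2-|\zeta|^2)^2d\zeta
 =\omega_d\rho^d\Bigl(4\beta^2+\frac{8\beta\rho^2}{d+2}
                     +\frac{8\rho^4}{(d+2)(d+4)}\Bigr).
\]
Put $m=d+2$ and $v=m\beta/\rho^2$, so that $\rho^{-2}=1+v/m$. The last expression
is at most $4\omega_dm^{-2}g(v)$, where
\[
 g(v)=(v^2+2v+2)(1+v/m)^{-(m+2)/2}.
\]
Plancherel's identity $\int|\widehat\chi|^2=(2\pi)^d|\Omega|$ now gives
$\Tr A^2\le4m^{-2}\mathcal W\sup g$. By \eqref{eq:rank},
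$N^<_\Omega(1)\ge\mathcal W/\sup g$, and it suffices to show that $g\le4$ on
$[0,\infty)$.

For $0\le v\le4$, the inequality $\log(1+x)\ge2x/(2+x)$ gives
$(1+v/m)^{(m+2)/2}\ge e^{v/2}$. The function $(v^2+2v+2)e^{-v/2}$ is largest at
$v=1+\sqrt3$. Its value there is
\[
 4(2+\sqrt3)e^{-(1+\sqrt3)/2}<4(2+\sqrt3)e^{-4/3}<4.
\]
For $v\ge4$, we have $m(v-3)\ge2v-2$ because $m\ge6$. Hence
\[
 (\log g)'(v)\le\frac2{v+1}-\frac{m+2}{2(m+v)}\le0.
\]
So $g\le4$ everywhere, and Theorem~\ref{thm:factor} is proved.\qed

\section{Removal of a prismatic hole}\label{sec:hole}

In this section $\Lambda=k^2$, and $C$ denotes constants that depend only on
$d$. Let $I\subset\R$ be a compact interval of length $0<T\le\ell$, and let
$F\subset[-\ell/2,\ell/2]^{d-1}$ be compact. Put
\begin{equation}\label{eq:box}
 B=(-\ell,\ell)^{d-1}\times I^\circ,\qquad Z=F\times I.
\end{equation}

\subsection{A local count that is uniform in the hole}

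\begin{lemma}\label{lem:local}
If $\ell k\ge1$, then
\[
 \ind\bigl(Q_{B\setminus Z,\Lambda};H^1_0(B)\bigr)
 \ge L_{0,d}|B\setminus Z|k^d-C(\ell k)^{d-1}.
\]
\end{lemma}

\begin{proof}
Put $n=d-2$ and $D=(-\ell,\ell)^{d-1}\setminus F$. Let $X$ be the span of the
orthonormal functions
\[
 \phi_\eta(y)=\ell^{-n/2}\prod_{i=1}^n\sin\bigl(\eta_i(y_i+\ell)\bigr),
 \qquad \eta\in\frac\pi{2\ell}\{1,2,\ldots\}^n,\quad|\eta|<k,
\]
on $(-\ell,\ell)^n$. For $n=0$, take $X=\C$. Then $p=\dim X\le C(\ell k)^n$.
Define $V(s)$ on $X$ by
$\langle f,V(s)f\rangle=\int_{D_s}(\Lambda|f|^2-|\nabla f|^2)$. Thus $V\le k^2$,
and $V=0$ for $|s|\ge\ell$. We claim that
\begin{equation}\label{eq:localtrace}
 \int_\R\Tr V\ge L_{1,n}k^{n+2}|D|-C\ell^nk^{n+1}.
\end{equation}

For $n=0$ this is immediate, so let $n\ge1$. Put
$S=\sum_\eta(\Lambda-|\eta|^2)$ and
$e(y)=\sum_\eta(\Lambda\phi_\eta^2-|\nabla\phi_\eta|^2)$. For $|s|<\ell$ we have
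$\Tr V(s)=S-\int_{F_s}e$. The function $(\Lambda-|\eta|^2)_+$ is
$2k$-Lipschitz, so comparison with an integral gives
\[
 S=(2\ell)^nL_{1,n}k^{n+2}+O(\ell^{n-1}k^{n+1}).
\]
Expand $e$ by the double-angle formulas. Its constant term is $(2\ell)^{-n}S$.
Each other term has the form
\[
 \pm(2\ell)^{-n}\sum_\eta\Bigl(\Lambda+\sum_{i=1}^n\pm\eta_i^2\Bigr)
 \prod_{i\in\mathcal I}\cos\bigl(2\eta_i(y_i+\ell)\bigr),
 \qquad\mathcal I\ne\emptyset.
\]
Fix $i\in\mathcal I$ and sum first over $\eta_i=\pi j/(2\ell)$. For $y\in F_s$,
the cosine is $\cos j\vartheta$ with $\pi/2\le\vartheta\le3\pi/2$, so its partial
sums are bounded by $\sqrt2$. The coefficient is monotone in $j$ and has modulus
at most $2\Lambda$. Summation by parts bounds this inner sum by $C\Lambda$. The
other indices take at most $C(\ell k)^{n-1}$ values. Hence
$e=(2\ell)^{-n}S+O(k^{n+1}/\ell)$ on $F_s$. It follows that
$\Tr V(s)=L_{1,n}k^{n+2}|D_s|+O(\ell^{n-1}k^{n+1})$, which proves
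\eqref{eq:localtrace}.

Let $\widetilde\nu(\xi)$ and $\nu_0(\xi)$ be the indices of $h_{V,\xi}$ on
$H^1(\R;X)$ and on $H^1_0((-\ell,\ell);X)$. Both vanish for $\xi\ge k$. The
requirement $\psi(\pm\ell)=0$ imposes $2p$ conditions, and discarding the part
outside $(-\ell,\ell)$ does not increase the form. So
$\nu_0\ge\widetilde\nu-2p$. Also $\nu_0(0)\le2p\ell k/\pi$, because $V\le k^2$.

Write $I=[t_0,t_0+T]$, and use the trial functions
$\sum_{j\ge1}\psi_j(s,y)\sin(\pi j(t-t_0)/T)$ with
$\psi_j\in H^1_0((-\ell,\ell);X)$. They lie in $H^1_0(B)$. Comparing forms as in
\eqref{eq:comparison} and using Lemma~\ref{lem:sum}, we see that the index in
the lemma is at least
\[
 \sum_{j\ge1}\nu_0\Bigl(\frac{\pi j}T\Bigr)
 \ge\frac T\pi\int_0^k\nu_0(\xi)\,d\xi-\nu_0(0)
 \ge\frac T{4\pi}\int_\R\Tr V-\frac{2pk(T+\ell)}\pi.
\]
Now apply \eqref{eq:localtrace}, \eqref{eq:constants} and $T\le\ell$.
\end{proof}

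\subsection{Separating the box from the host}

\begin{lemma}\label{lem:separate}
There is a constant $A>2\sqrt d$, depending only on $d$, with the following
property. Let $\Omega$ be a bounded Lipschitz domain that contains the ball of
radius $A\ell$ about the center $x_0$ of $B$. For all $k$ above a threshold
depending only on $d$ and $\ell$, the index of $Q_{\Omega,\Lambda}$ on
$\{u\in H^1(\Omega):u=0\text{ in }B\}$ is at least
\[
 N^<_\Omega(\Lambda-1)-L_{0,d}|B|k^d-C(\ell k)^{d-1}.
\]
\end{lemma}

\begin{proof}
Let $u=\sum_jc_j\phi_j$ be a combination of orthonormal Neumann eigenfunctions
of $\Omega$ with $\lambda_j<\Lambda-1$. Write $\|u\|$ for its $L^2$ norm. Then
$Q_{\Omega,\Lambda}(u)\le-\|u\|^2$.

As in \cite{JL}, the function $\sum_jc_j\cosh(\tau\sqrt{\lambda_j})\phi_j(x)$ is
harmonic in $\Omega\times\R$ and equals $u$ at $\tau=0$. Its $L^2$ norm on
$\Omega\times(-A\ell,A\ell)$ is at most $\sqrt{2A\ell}\,e^{A\ell k}\|u\|$. Let
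$T_mu$ be the Taylor polynomial of $u$ of degree $m$ at $x_0$. If $A$ is large
enough, the interior derivative estimates for harmonic functions
\cite[Section~2.2.3]{Evans} give
\[
 \|u-T_mu\|_{C^1(\{|x-x_0|\le2\sqrt d\,\ell\})}
 \le C_\ell\,2^{-m}e^{A\ell k}\|u\|.
\]
Here $C_\ell$ depends only on $d$ and $\ell$.

Choose a cutoff $\chi$ that equals one on $\{|x-x_0|\le\sqrt d\,\ell\}$, a set
containing $\overline B$, and is supported in $\{|x-x_0|<2\sqrt d\,\ell\}$. Put
\[
 m=\lceil2A\ell k+6\log k\rceil,\qquad f=u-\chi\,(u-T_mu).
\]
For large $k$ we have $\|f-u\|_{H^1}\le k^{-3}\|u\|$. Since
$\|\nabla u\|\le k\|u\|$,
\[
 Q_{\Omega,\Lambda}(f)\le(-1+C/k)\|u\|^2<0\qquad(u\ne0).
\]

Require $T_mu$ to vanish on the $2d$ hyperplanes containing the faces of $B$.
This imposes at most $2d(m+1)^{d-1}\le C(\ell k)^{d-1}$ linear conditions on $u$
when $k$ is large. Since $f=T_mu$ on $\overline B$, we then have
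$f|_B\in H^1_0(B)$ and $f_{\rm out}=f\mathbf1_{\Omega\setminus B}\in H^1(\Omega)$.

Require also that $f|_B$ be orthogonal to the Dirichlet eigenfunctions of the box
$B$ with eigenvalues below $\Lambda$. There are at most $L_{0,d}|B|k^d$ of them.
Then $Q_{B,\Lambda}(f)\ge0$, so $Q_{\Omega,\Lambda}(f_{\rm out})<0$ for $u\ne0$.
The functions $f_{\rm out}$ form the required subspace.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:hole}]
Let $\ell>0$ satisfy $A\ell<\operatorname{dist}(K,\partial\Omega)$. Let
$Z\subset K$ be a nonempty prism of diameter at most $\ell/2$. After a rigid
motion it has the form \eqref{eq:box} with $0\in F$. The center of $B$ then lies
in $K$.

The subspace in Lemma~\ref{lem:local} consists of functions supported in
$\overline B$, and that in Lemma~\ref{lem:separate} of functions vanishing in
$B$. Restrict both to $\Omega\setminus Z$ and take their direct sum. For large
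$k$ this gives
\[
 N^<_{\Omega\setminus Z}(\Lambda)
 \ge N^<_\Omega(\Lambda-1)-L_{0,d}|Z|k^d-C(\ell k)^{d-1}.
\]
By \eqref{eq:enhanced},
$N^<_\Omega(\Lambda-1)\ge L_{0,d}|\Omega|k^d+b_1k^{d-1}-o(k^{d-1})$. Fix $\ell$
so small that $C\ell^{d-1}\le b_1/4$. There is then a $k_0$, independent of $Z$,
such that
\begin{equation}\label{eq:high}
 N^<_{\Omega\setminus Z}(\Lambda)
 \ge L_{0,d}|\Omega\setminus Z|k^d+\frac{b_1}2k^{d-1}\qquad(k\ge k_0).
\end{equation}

For $k\le k_0$ we follow \cite[Section~3]{HJLW}. The eigenfunctions of $\Omega$
with eigenvalues below $k_0^2$ span a finite-dimensional space of smooth
functions. On this space $\sup_K|u|^2\le\mu\|u\|^2$ for some constant $\mu$. Put
$\varepsilon=\mu|Z|$. Restriction to $\Omega\setminus Z$ does not increase the
Dirichlet integral, and it retains at least $(1-\varepsilon)\|u\|^2$. Hence, if
$\varepsilon<1$,
\[
 N^<_{\Omega\setminus Z}(\Lambda)\ge N^<_\Omega((1-\varepsilon)\Lambda)
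 \ge L_{0,d}|\Omega|k^d+b_2-\frac d2\varepsilon L_{0,d}|\Omega|k_0^d.
\]
Choose $\delta\le\ell/2$ so small that $\varepsilon<1$ and the last term is at
most $b_2/2$ whenever $Z$ has diameter at most $\delta$. The surplus is then at
least $b_2/2$ for $k\le k_0$. Together with \eqref{eq:high}, this proves the
theorem with
\[
 b_2'=\tfrac12\min\{b_2,\,b_1k_0^{d-1}\},\qquad b_1'=b_2'/k_0^{d-1}.\qedhere
\]
\end{proof}

\section{Conclusion and further questions}\label{sec:conclusion}

One direction of constant thickness, linear or angular, is enough for the
Neumann P\'olya inequality, whatever the geometry in the other directions. For
arbitrary domains we obtain the sharp constant from Riesz order $1/2$ on, and the
counting inequality up to an absolute factor. The full conjecture is not proved
here. It would require lowering the order in Theorem~\ref{thm:riesz} to zero, or
raising the factor in Theorem~\ref{thm:factor} to one.

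The nearest open case is the uncut solid of revolution. There the angular
momentum is an integer and cannot be averaged, and Lemma~\ref{lem:sum} has no
analogue for the resulting lattice sum. Indeed, for a positive integer $j$ the
scalar potential $V(s)=j(j+1)/\cosh^2s$ has the bound states
$-1^2,-2^2,\ldots,-j^2$. Thus
\[
 \sum_{m\in\Z}\ind h_{V,m}=j^2<j(j+1)=\frac12\int_\R V.
\]
To remove the term $N^{\rm ax}_\Sigma$ from Proposition~\ref{prop:closed}, one
would have to use more than the trace of the potential, for instance the energy
discarded in \eqref{eq:comparison}. Doing so would extend the shell theorem of
\cite{Li} to all solids of revolution.

\end{document}
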